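# Multiscale Analysis in Momentum Space for Twisted Bilayers: Absolute Continuity at Every Diophantine Angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the tight-binding Hamiltonian of two periodic planar layers with incommensurate lattices and weak analytic interlayer hopping. For every Diophantine pair of lattices and every relative shift, we prove that the spectrum is purely absolutely continuous away from the energies at which a Fermi curve of one layer contains a straight line. The result covers weakly coupled twisted bilayer graphene at every Diophantine angle, including the dodecagonal quasicrystal at $30^\circ$. The proof is a multiscale analysis in momentum space, and no angles are removed in the course of it.

## 1. Introduction

Let $\Lambda_1,\Lambda_2\subset\mathbb R^2$ be lattices with dual lattices $\Lambda_1^*,\Lambda_2^*$. On $\ell^2(\Lambda_1;\mathbb C^m)\oplus\ell^2(\Lambda_2;\mathbb C^m)$ we consider
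$$H=\begin{pmatrix}H_1&\varepsilon T\\ \varepsilon T^*&H_2\end{pmatrix},\qquad (T\psi)(R_1)=\sum_{R_2\in\Lambda_2}t(R_1-R_2-y)\psi(R_2).\tag{1.1}$$
Here $\varepsilon\in\mathbb R$, and $y\in\mathbb R^2$ is the relative shift of the layers. Each $H_j$ is a self-adjoint convolution operator with matrix symbol $h_j(k)$. We assume that $h_j$ and the Fourier transform $\hat t$ of $t$ are holomorphic for $|\operatorname{Im}k|<\kappa$, with
$$\|h_j(k)\|\le C,\qquad \|\hat t(k)\|\le Ce^{-\kappa|\operatorname{Re}k|}.\tag{1.2}$$
The usual hopping function $\exp(-\sqrt{|x|^2+d^2})$, $d>0$, is admissible.

The pair of lattices is called *Diophantine* if, for some $\gamma>0$ and $\mu\ge1$,
$$|X_1-X_2|\ge\gamma(|X_1|+|X_2|)^{-\mu}\tag{1.3}$$
for all nonzero pairs $(X_1,X_2)$ in $\Lambda_1\times\Lambda_2$ and in $\Lambda_1^*\times\Lambda_2^*$. Let $\mathcal E$ be the set of real $E$ for which $\det(h_1-E)$ or $\det(h_2-E)$ vanishes identically on a straight line.

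The main example is twisted bilayer graphene. There $\Lambda_1$ is triangular, the second layer is the first one rotated by an angle $\theta$, and
$$h_1=\begin{pmatrix}0&f\\ \bar f&0\end{pmatrix},\qquad f(k)=e^{-ik\cdot e_1}\sum_{i=1}^3\left(e^{ik\cdot e_i}+t_3e^{-2ik\cdot e_i}\right).\tag{1.4}$$
The $e_i$ are the unit bond vectors, and $t_3\in\mathbb R$ is the third-neighbor hopping.

Operator (1.1) is usually replaced by the periodic model of [BM], whose dynamics approximates the true one for a finite time [WKML]. For (1.1) itself, the density of states, Kubo formulas and the momentum representation are studied in [CCL], [MCLO]. Stability of the semimetallic phase under a Diophantine condition is obtained in [JM]. These results do not determine the spectral type. The $30^\circ$ bilayer has been produced experimentally [A], and localization in dodecagonal bilayers has been reported numerically [PKL]. To our knowledge, the spectral type has remained open at every incommensurate angle.

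For quasi-periodic Schrödinger operators in dimension one, pure absolute continuity at small coupling or high energy goes back to Eliasson [E]. Less is known in higher dimensions. Karpeshina and Shterenberg [KS1], [KS2] constructed an absolutely continuous branch in the plane for fixed non-Liouville frequencies, without excluding singular spectrum. Absolutely continuous spectrum is also obtained in [B1], [KPS], and absence of eigenvalues in [S]. The latter results, like the localization theorems of [BGS], [B2], [JLS], discard a set of frequencies depending on the potential. They therefore give no information about a prescribed angle. The arithmetic localization theorem of [CSZ] concerns a one-dimensional phase, whereas the momentum here is two-dimensional.

Our results are as follows.

**Theorem 1.1.** *Assume (1.2) and (1.3), and let $I\subset\mathbb R\setminus\mathcal E$ be compact. There is $\varepsilon_0>0$ such that, for $|\varepsilon|<\varepsilon_0$ and every $y$, the spectrum of $H$ in $I$ is purely absolutely continuous.*

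**Corollary 1.2.** *For twisted bilayer graphene at a Diophantine angle, and for every shift, the following holds.*

1. *If $t_3\notin\{0,\frac12\}$ and $\varepsilon$ is small, the whole spectrum is purely absolutely continuous.*
2. *If $t_3=0$, $\eta>0$ and $|\varepsilon|<\varepsilon_0(\eta)$, the spectrum is purely absolutely continuous outside the $\eta$-neighborhoods of $\pm1$. In particular, this holds near the Dirac energy $0$.*

*Almost every angle is Diophantine, and so is $\theta=30^\circ$.*

The threshold $\varepsilon_0$ depends on the constants in (1.3). We make no claim about the magic-angle regime.

The method rests on the key idea of [KS1]. At each scale, the resonant momenta form a semi-algebraic set containing no segments. Chords of a convex piece of such a set cannot repeat, so the set contains few points of the quasi-periodic lattice. This bounds the number of poles of the resolvent along a line, and hence rules out segments at the next scale. The chord argument originates with Jarník [J], and a related count appears in [BK]. Combining a sublinear count with Cartan's estimate is due to [BGS].

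Two further arguments complete the proof. First, a determinant is unchanged by conjugation with an exponential weight. This gives decay of the resolvent in one step, in place of the hierarchy of clusters in [KS1]. Second, we do not prove localization in momentum space, which is where frequencies are normally discarded. We use only confinement for long finite times, of the kind derived from large deviation estimates in [L], [SS]. Finite-volume spectral measures turn out to be almost translation invariant at small scales, so the smoothed spectral measures of $H$ converge in $L^1$. Algebraic control of eigenvalue branches was used in [GS], together with localization, to prove absolute continuity of a density of states.

Section 2 introduces the fiber operators and resonant sets. Section 3 starts the procedure, Section 4 counts lattice points, and Section 5 carries out the induction. Theorem 1.1 is proved in Section 6. The appendices contain a lemma on measures and the proof of Corollary 1.2.

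## 2. Preliminary Remarks

Throughout, $|\varepsilon|\le1$. Constants depend on the data in (1.2), (1.3) and on the lattices, $h_j$ and $I$. Exponents in expressions such as $N^C$ and $B^C$ are absolute. All scales are large.

The set $\mathcal E$ is closed, by periodicity and compactness. We enlarge $I$ to a finite union of closed intervals disjoint from $\mathcal E$, and prove absolute continuity in its interior.

It suffices to treat the spectral measure of one basis vector. Translating each layer by a vector of its own lattice changes only $y$. We may thus assume that the basis vector sits at the origin and that $y$ is bounded. We then absorb $y$ into $t$, which preserves (1.2) with uniform constants.

### 2.1. Fiber operators

Let $\mathcal X$ be the set of *sites* $s=(j,G,\alpha)$, where $j=1,2$, $G\in\Lambda^*_{3-j}$ and $1\le\alpha\le m$. Give $s$ the position $x(s)=G$ if $j=1$ and $x(s)=-G$ if $j=2$. Put $d(s,s')=|x(s)-x(s')|$ and $\mathcal X_N=\{|x|\le N\}$, and let $P_N$ be the projection onto $\ell^2(\mathcal X_N)$. The letter $o$ denotes any of the $2m$ sites with $x=0$.

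Set $\hat\psi_j(p)=|\Lambda_j|^{1/2}\sum_Re^{-ip\cdot R}\psi_j(R)$, where $|\Lambda_j|$ is the covolume. By Poisson summation, for summable $\psi$ the operator $H$ acts on the bounded sequence $u(j,G)=\hat\psi_j(k+G)$ by a Hermitian matrix $H(k)$. Its nonzero blocks are
$$H(k)_{(j,G),(j,G)}=h_j(k+G),\qquad H(k)_{(1,G_2),(2,G_1)}=\frac{\varepsilon\,\hat t(k+G_1+G_2)}{(|\Lambda_1||\Lambda_2|)^{1/2}},$$
and the adjoints of the latter.

Fix a square $Q$ centered at $0$ such that $\frac12Q$ contains fundamental parallelograms of both dual lattices. The entries of $H(k)$ extend holomorphically to a complex neighborhood of $2Q$. There they and their first derivatives are bounded by $Ce^{-\kappa d(s,s')}$.

For $A_j\in\Lambda_j^*$, the relabeling $(j,G,\alpha)\mapsto(j,G-A_{3-j},\alpha)$ carries $H(k)$ to $H(k+A_1+A_2)$. It changes distances by at most $|A_1+A_2|$.

### 2.2. Semi-algebraic sets and Cartan's estimate

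A set has *complexity* $B\ge2$ if it is a Boolean combination of sign conditions on at most $B$ polynomials of degree at most $B$. The complexity of a function is that of its graph. We use two standard facts [BPR].

- A set defined from such sets by a first-order formula in a bounded number of variables has complexity $B^C$.
- In bounded dimension, a set of complexity $B$ splits into $B^C$ cylindrical cells of complexity $B^C$. On the line the cells are points and intervals. In higher dimension they are graphs of continuous functions, or bands between two such graphs, over lower-dimensional cells.

In particular, after $B^C$ points are removed, a function of one variable of complexity $B$ is $C^2$, and its first two derivatives have constant signs (possibly zero) on each remaining interval. A semi-algebraic function of two variables is $C^1$ off a null set.

The next lemma is a form of Cartan's minimum modulus estimate [Le, Lecture 11].

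**Lemma 2.1.** *Let $D$ be holomorphic in $|z|<20R$, with $|D|\le e^Y$, $Y\ge1$. Suppose $|D(z_1)|\ge e^{-Y}$ for some $|z_1|\le R$. If $0<r\le R$, there is a real $z$, $|z|\le r/2$, with $|D(z)|\ge\exp(-CY\log(2R/r))$.*

### 2.3. Resonant sets

Put
$$\delta=\frac1{4\mu},\qquad\tau=\frac\delta4,\qquad r(N)=e^{-N^\tau}.$$
For $k\in Q$ and $E\in I$ define
$$F_N(k,E)^2=\max_o\min_{w\in\ell^2(\mathcal X_N)}\Big(e^{-2N}\|w\|^2+e^{2\sqrt N}\big\|e^{|x|/N}\big((H(k)-E)w-\delta_o\big)\big\|^2\Big).$$
The inductive statement is:

**P($N$).** *For every $E\in I$, every segment of length $r(N)$ in $Q$ contains a point $k$ with $F_N(k,E)\le1$.*

For $k\in2Q$, call a site $s$ *$N$-regular* at $(k,E)$ if there is a vector $w_s$, supported within distance $2N$ of $s$, such that
$$\|w_s\|\le2e^N,\qquad (H(k)-E)w_s=\delta_s+g_s,\qquad|g_s(s')|\le4e^{-\sqrt N-d(s,s')/N}.\tag{2.1}$$

**Lemma 2.2.** *Assume P($N$). For each $E\in I$ there is a set $Z_N(E)\subset Q$ of complexity $N^C$ with the following properties.*

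1. *It contains no segment of length $r(N)$. Hence its area, and the length of its intersection with any line, are at most $N^Cr(N)$.*
2. *Let $k\in2Q$, $s=(j,G,\alpha)$ and $a\in G+\Lambda_j^*$. If $k+a\in Q\setminus Z_N(E)$, then $s$ is $N$-regular at $(k,E)$.*

*Proof.* In the matrix $H(k)P_N$, discard the rows outside $\mathcal X_{N^2}$. Replace the other entries by polynomials of degree $O(N)$ that approximate them on $Q$ within $e^{-5N}$. This is possible by analyticity. After multiplication by $e^{|x|/N}$, the matrix has changed by at most $e^{-3N}$ in norm. So $F_N$ is replaced by a function $\tilde F_N=(1+O(e^{-N}))F_N$.

For each $o$, the new minimum is that of a quadratic function of $w$ with positive definite leading part and polynomial coefficients. By Cramer's rule it is a rational function of $k$ of degree at most $N^C$. Put $Z_N(E)=\{\tilde F_N>3/2\}$.

On this set $F_N>1$, which gives part 1. Off it $F_N\le2$. The relabeling of Section 2.1 then gives part 2, since $|a|\le C$. ∎

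**Lemma 2.3.** *Let $\mathcal G$ be a set of $N$-regular sites, and let $\mathcal G^+$ be its $2N$-neighborhood. Let $\rho$ be a bounded real function with $|\rho(s)-\rho(s')|\le d(s,s')/(2N)$. Then, for $u\in\ell^2(\mathcal X)$,*
$$\|1_{\mathcal G}e^\rho u\|\le e^{2N}\|1_{\mathcal G^+}e^\rho(H(k)-E)u\|+\tfrac14\|e^\rho u\|.$$

*Proof.* For $s\in\mathcal G$ we have $u(s)=\langle(H(k)-E)u,w_s\rangle-\langle u,g_s\rangle$. After conjugation by $e^\rho$, the Schur test and (2.1) bound the two kernels by $CN^2e^N$ and $CN^2e^{-\sqrt N}$. ∎

## 3. Step I

The scales are $L_{i+1}=L_i^K$. Three consecutive scales will always be denoted by
$$n=L_{i-1},\qquad M=L_i,\qquad N=L_{i+1}.$$
Let $C_0\ge1$ be the absolute constant of Corollary 4.3 below. We fix $K$ so large that
$$K\tau\ge4,\qquad n^{C_0}M\le N^{\delta/8}.\tag{3.1}$$
Then we take $L_0$ large. Neither choice depends on $\varepsilon$.

**Lemma 3.1.** *If $\varepsilon$ is sufficiently small, P($L_0$) and P($L_1$) hold.*

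*Proof.* Let $L$ be $L_0$ or $L_1$. Take a segment of length $r(L)$ in $Q$, with midpoint $k_0$ and unit direction $v$. Put
$$D(z)=\prod_{j=1,2}\det\big(h_j(k_0+zv)-E\big),\qquad R=\kappa/40.$$
Since $E\notin\mathcal E$, the function $D$ is not identically zero. By compactness, $\max_{[-R,R]}|D|\ge c$ uniformly in $(k_0,v,E)$.

Lemma 2.1 gives a point $k$ of the segment where $|D|\ge e^{-CL^\tau}$. At this point $\|(h_j(k)-E)^{-1}\|\le e^L/2$ for both $j$. For $o$ in layer $j$, take $w=(h_j(k)-E)^{-1}\delta_o$, supported at $x=0$. Its weighted residual is at most $C|\varepsilon|e^L$. Thus $F_L(k,E)\le1$ for small $\varepsilon$. ∎

No further restriction on $\varepsilon$ will be imposed.

## 4. Preparation for the Induction. Lattice Points in the Resonant Set

Let $\Gamma_N=\{G_1+G_2:\ G_j\in\Lambda_j^*,\ |G_j|\le N\}$. By (1.3), the representation $G_1+G_2$ is unique, and distinct points of $\Gamma_N$ are at distance at least $\gamma(4N)^{-\mu}$. Put $\ell=N^{-2\delta}$.

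**Lemma 4.1.** *The set $\Gamma_{2N}$ has at most $CN^2\ell^2$ points of length at most $\ell$.*

*Proof.* Take a Schwartz function $\chi\ge0$ with $\chi\ge1$ on the unit disc and $\hat\chi$ supported in the unit disc. By Poisson summation, the number of points is at most
$$\sum_{G_1,G_2}\chi\Big(\frac{G_2}{2N}\Big)\chi\Big(\frac{G_1+G_2}{\ell}\Big)=cN^2\ell^2\sum_{R_j\in\Lambda_j}\hat\chi(\ell R_1)\,\hat\chi\big(2N(R_2-R_1)\big).$$
A nonzero term requires $|R_1|\le\ell^{-1}$ and $|R_1-R_2|\le1/(2N)$. Since $\ell^\mu=N^{-1/2}$, condition (1.3) leaves only $R_1=R_2=0$. ∎

**Lemma 4.2.** *Let $Z\subset Q$ have complexity $B$ and contain no segment of length $r\le N^{-2\mu}$. Then, for every $k\in\mathbb R^2$,*
$$\#\big(Z\cap(k+\Gamma_N)\big)\le B^CN^{1-\delta}.$$

*Proof.* Distinct points of $k+\Gamma_N$ are more than $5r$ apart. Split $Z$ into $B^C$ cells. A cell lying on a vertical line contains at most one of these points.

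Every other cell is the graph of a function $f$, or a band $f<g$, over an open interval. After subdivision, $f$ and $g$ are $C^2$ and monotone, and each is affine or has a strictly monotone derivative. Fix such a cell, and let $\mathcal P$ be the set of points of $k+\Gamma_N$ in it. Assume $\#\mathcal P\ge2$.

*Chords.* Vertical sections of the cell have length at most $r$, so the points of $\mathcal P$ have distinct abscissae. A chord joining two of them is longer than $r$, and hence leaves the cell.

If the cell is a graph, then $f$ is not affine. By Rolle's theorem, $f'$ equals the slope of the chord at a point strictly between its ends.

If the cell is a band, the chord meets the graph of $f$ or of $g$. In the first case $f$ is strictly concave, and in the second $g$ is strictly convex. In either case the derivative of that function equals the slope of the chord at a point strictly between its ends.

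The two cases cannot both occur in one band. Otherwise an affine function would separate $f$ from $g$, and its graph would lie in the band except for at most two points. That graph would have length at most $3r$, so the band would have diameter at most $5r$. This contradicts $\#\mathcal P\ge2$.

Thus a single strictly monotone derivative accounts for all slopes. Consequently, two chords over disjoint open intervals are never parallel.

*Differences.* Suppose that $q-p=q'-p'\neq0$ for two different pairs in $\mathcal P$. We may assume that $p$ lies to the left of both $q$ and $p'$. Then either $[p,q]$ and $[p',q']$, or $[p,p']$ and $[q,q']$, are parallel chords over disjoint open intervals. This is impossible, so every nonzero difference occurs only once.

*Counting.* By monotonicity, the cell is covered by $C/\ell$ sets of diameter at most $\ell$. Put $J=\#\mathcal P$. By the Cauchy–Schwarz inequality, at least $cJ^2\ell$ ordered pairs of points lie in a common set. Lemma 4.1 gives $cJ^2\ell\le J+CN^2\ell^2$. Therefore
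$$J\le C(\ell^{-1}+N\ell^{1/2})\le CN^{1-\delta}.\qquad∎$$

**Corollary 4.3.** *Assume P($n$). For all $k\in Q$ and $E\in I$, at most $n^{C_0}N^{1-\delta}$ sites of $\mathcal X_N$ fail to be $n$-regular.*

*Proof.* For $s=(j,G,\alpha)\in\mathcal X_N$ choose $a(s)\in G+\Lambda_j^*$ with $k+a(s)\in\frac12Q$. Then $a(s)\in\Gamma_{2N}$, and each value comes from at most $2m$ sites. If $s$ is not regular, then $k+a(s)\in Z_n(E)$. Since $r(n)\le(2N)^{-2\mu}$, Lemma 4.2 applies. ∎

## 5. Induction

**Theorem 5.1.** *P($n$) and P($M$) imply P($N$). Hence, for small $\varepsilon$, P($L_i$) holds for all $i$.*

Fix $E\in I$ and a segment of length $r(N)$ in $Q$, with midpoint $k_0$ and unit direction $v$. Let $\partial=\{N-2M<|x|\le N\}$. Let $S$ be the set of sites of $\mathcal X_N\setminus\partial$ that are not $n$-regular at $k_0$. By Corollary 4.3 and (3.1),
$$M(|S|+1)\le2N^{1-7\delta/8}.\tag{5.1}$$

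### 5.1. Model operator

On $\ell^2(\mathcal X_N)$ define
$$A(z)=P_N\big(H(k_0+zv)-E\big)P_N,\qquad B_0(z)=A(z)-i1_\partial,\qquad B(z)=B_0(z)-i1_S.$$
The absorbing terms allow us to avoid resolvents on domains of complicated shape.

Let $\Sigma\subset[0,N]$ be the set of radii within $2n^3$ of $|x(s)|$ for some $s\in S\cup\partial$. By (5.1), $|\Sigma|\le N/4$. Put
$$\rho(s)=\frac1{4n}\,\big|[0,\min(|x(s)|,N)]\setminus\Sigma\big|.$$
Then $\rho\ge0$, $\rho(o)=0$, and
$$\rho(s)\ge\frac N{16n}\quad\text{when }|x(s)|\ge N/2.\tag{5.2}$$
For an operator $X$ we write $X_\rho=e^\rho Xe^{-\rho}$.

**Lemma 5.2.** *$B(0)$ is invertible, and $\|B(0)_\rho^{-1}\|\le e^{n^2/2}$.*

*Proof.* Let $\Pi=1_{S\cup\partial}$, $u\in\ell^2(\mathcal X_N)$, $\phi=e^\rho u$ and $f=B(0)_\rho\phi$. Put
$$\chi(s)=\frac{\min\{d(s,S\cup\partial),n^3\}}{4n},\qquad X=\|e^\chi\phi\|\ge\|\phi\|.$$
Apply Lemma 2.3 at scale $n$, with weight $\rho+\chi$ and $\mathcal G=\mathcal X_N\setminus(S\cup\partial)$. Here $\mathcal G^+\subset\mathcal X_N$, $A(0)=B(0)+i\Pi$, and $\chi=0$ on $S\cup\partial$. We obtain
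$$X\le3e^{2n}\big(e^{n^2/4}\|f\|+\|\Pi\phi\|\big).\tag{5.3}$$

Let $\mathcal R=A(0)_\rho-A(0)$, so that $\|\mathcal R\|\le C$. Since $A(0)$ is self-adjoint, the imaginary part of $\langle f,\phi\rangle$ gives
$$\|\Pi\phi\|^2\le\|f\|X+|\langle\mathcal R\phi,\phi\rangle|.$$
If $d(s,S\cup\partial)\le n^3$ and $d(s,s')\le n^3$, then $\rho(s)=\rho(s')$. Hence the rows of $\mathcal R$ indexed by such $s$ form a matrix of norm at most $e^{-\kappa n^3/4}$. On all other rows $\chi=n^2/4$. Thus $|\langle\mathcal R\phi,\phi\rangle|\le Ce^{-n^2/4}X^2$.

Squaring (5.3), we get
$$X^2\le18e^{4n}\big(e^{n^2/2}\|f\|^2+\|f\|X+Ce^{-n^2/4}X^2\big).$$
For large $n$ this implies $X\le e^{n^2/2}\|f\|$. ∎

### 5.2. The determinant

Put $R=e^{-n^3}$. Since $\|(A(z)-A(0))_\rho\|\le C|z|$, we have $\|B(z)_\rho^{-1}\|\le2e^{n^2/2}$ for $|z|<20R$. On $\ell^2(S)$ define
$$\mathcal T(z)=1+i1_SB(z)^{-1}1_S,\qquad D(z)=\det\mathcal T(z)=\det\mathcal T(z)_\rho,$$
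with $D=1$ if $S$ is empty. Then $D$ is holomorphic, $\|\mathcal T_\rho\|\le e^{n^2}$, and $|D|\le e^{n^2|S|}$.

The operators $B_0$ and $\mathcal T$ are invertible simultaneously, and in that case
$$\mathcal T^{-1}=1-i1_SB_0^{-1}1_S,\qquad B_0^{-1}=B^{-1}-iB^{-1}1_S\mathcal T^{-1}1_SB^{-1}.\tag{5.4}$$

**Lemma 5.3.** *There is $z_1\in[-R,R]$ with $|D(z_1)|\ge e^{-6M|S|}$.*

*Proof.* Choose $a(s)$ for $k_0$ as in Corollary 4.3. The set of $z\in[-R,R]$ such that $k_0+zv+a(s)\in Z_M(E)$ for some $s\in\mathcal X_N$ has length at most $CN^2M^Cr(M)$. This is less than $R$, because $M^\tau\ge n^4$. Take $z_1$ outside this set. Then all sites of $\mathcal X_N$ are $M$-regular at $k_0+z_1v$.

Lemma 2.3, at scale $M$ with zero weight and $\mathcal G=\mathcal X_N\setminus\partial$, gives
$$\|u\|\le3e^{2M}\big(\|B_0(z_1)u\|+\|1_\partial u\|\big).$$
Taking imaginary parts also gives $\|1_\partial u\|^2\le\|B_0(z_1)u\|\,\|u\|$. Therefore $\|B_0(z_1)^{-1}\|\le e^{5M}$. By (5.4), $\|\mathcal T(z_1)^{-1}\|\le e^{6M}$. ∎

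### 5.3. Proof of Theorem 5.1

Apply Lemma 2.1 with $Y=6M(|S|+1)$. By (5.1), there is a real $z_2$, $|z_2|\le r(N)/2$, such that
$$|D(z_2)|\ge\exp(-CYN^\tau)\ge\exp(-CN^{1-5\delta/8}).$$
We have $\|\mathcal T_\rho^{-1}\|\le\|\mathcal T_\rho\|^{|S|-1}/|D|$. Together with (5.4), this yields
$$\|B_0(z_2)_\rho^{-1}\|\le\exp(N^{1-\delta/2}).$$

Put $k=k_0+z_2v$ and $w=B_0(z_2)^{-1}\delta_o$. Then $\|e^\rho w\|\le\exp(N^{1-\delta/2})$, and
$$(H(k)-E)w-\delta_o=i1_\partial w+(1-P_N)H(k)w.\tag{5.5}$$
On $|x|\ge N/2$ the vector $w$ is small, by (5.2) and the inequality $N/n\ge N^{1-\delta/8}$. The part of $w$ in $|x|<N/2$ enters (5.5) only through matrix entries at distance at least $N/2$.

It follows that (5.5), multiplied by $e^{|x|/N}$, has norm at most $e^{-N/(20n)}$. This holds for every $o$, so $F_N(k,E)\le1$. ∎

## 6. Proof of Absolute Continuity of the Spectrum

### 6.1. Finite-volume approximation

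Let $H_N(k)$ be a Hermitian matrix on $\ell^2(\mathcal X_N)$ whose entries are polynomials of degree $O(N)$, within $e^{-2N}$ of those of $P_NH(k)P_N$ on $Q$.

For $0<|\operatorname{Im}z|=\eta\le1$, conjugation by exponential weights (the Combes–Thomas estimate) bounds the kernel of $(H(k)-z)^{-1}$ by $2\eta^{-1}e^{-c\eta d(s,s')}$. Thus, in $\ell^1$ operator norm,
$$\|(H(k)-z)^{-1}\|\le C\eta^{-3},\qquad\|(H_N(k)-z)^{-1}\|\le CN\eta^{-1}.\tag{6.1}$$
The second bound follows from $\#\mathcal X_N\le CN^2$.

**Lemma 6.1.** *Let $k\in Q$, $E\in I$ and $z=E\pm i\eta$, where $r(N)\le\eta\le r(M)$. Then*
$$\big\|(H(k)-z)^{-1}\delta_o-(H_N(k)-z)^{-1}\delta_o\big\|_{\ell^1}\le\exp(-N^{\delta/3}).$$

*Proof.* Put $W=N^{3\delta/4}$. By Corollary 4.3 and (3.1), at most $N^{1-7\delta/8}$ sites of $\mathcal X_N$ are not $n$-regular. Hence, for some $a\in[N/4,N/2]$, the shell $||x|-a|\le2W$ contains none of them.

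Let $u=(H(k)-z)^{-1}\delta_o$ and $\rho=(2W-||x|-a|)_+/(2n)$. Since $(H(k)-E)u=\delta_o\pm i\eta u$, Lemma 2.3 gives
$$\|e^\rho u\|\le\eta^{-1}+e^{2n}\big(1+\eta\|e^\rho u\|\big)+\tfrac14\|e^\rho u\|.$$
As $\eta\le e^{-n^4}$, we get $\|e^\rho u\|\le4/\eta$. Therefore $|u|\le\exp(-N^{5\delta/8}/4)$ on $||x|-a|\le W$.

Put $u'=1_{\mathcal X_a}u$. Then $(H(k)-z)u'-\delta_o=[H(k),1_{\mathcal X_a}]u$. The $\ell^1$ norm of this vector is at most
$$C\sum_s|u(s)|\,e^{-\kappa||x(s)|-a|/2}\le\exp(-N^{\delta/2}).$$
With $H_N$ in place of $H$, the residual obeys twice this bound. By (6.1), both resolvents applied to $\delta_o$ are close to $u'$, with total error at most $\exp(-N^{\delta/3})$. ∎

### 6.2. Approximating measures

Let $\nu$ be the spectral measure of $H$ for the basis vector at the origin of layer $j$ with orbital $\alpha$. Put $o=(j,0,\alpha)$. Let $b$ be the indicator function of the sites with this layer and orbital. Let $\Omega\subset Q$ be a fundamental parallelogram of $\Lambda_j^*$. Then
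$$\int\frac{d\nu(\lambda)}{\lambda-z}=\frac1{|\Omega|}\int_\Omega\big\langle b,(H(k)-\bar z)^{-1}\delta_o\big\rangle\,dk,\qquad z\notin\mathbb R.\tag{6.2}$$
For large $|z|$ this follows from the Neumann series and Section 2.1. It extends to all nonreal $z$ by analyticity, since the resolvent is locally uniformly bounded on $\ell^1$.

Define a signed measure, of total variation at most $CN$, by
$$\nu_N(J)=\frac1{|\Omega|}\int_\Omega\operatorname{Re}\big\langle P_Nb,1_J(H_N(k))\delta_o\big\rangle\,dk.$$
Let $p_\eta$ be the Poisson kernel. Formula (6.2) and Lemma 6.1 give
$$\sup_I|\nu*p_\eta-\nu_N*p_\eta|\le\exp(-N^{\delta/3}),\qquad r(N)\le\eta\le r(M).\tag{6.3}$$
Let $\sigma_N$ be the restriction of $\nu_N$ to $I$. Norms of measures below are total variation norms.

**Lemma 6.2.** *If $0<\eta\le r(M)$, then $\|\sigma_N*p_\eta-\sigma_N\|\le1/N$.*

*Proof.* An eigenvalue $\lambda$ of $H_N(k)$ contributes to $\nu_N$ with weight
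$$\beta(k,\lambda)=-|\Omega|^{-1}\lim_{h\to0}h\operatorname{Re}\big\langle(H_N(k)-\lambda-h)^{-1}P_Nb,\delta_o\big\rangle.$$
By Cramer's rule, $\beta$ has complexity $N^C$. Also $|\beta|\le CN$.

Decompose into cells the two sets of pairs $(k,\lambda)\in\Omega\times I$ on which $\beta>0$ and $\beta<0$. Their fibers over $k$ are finite, so all cells are graphs $\lambda=\lambda(k)$. Thus $\sigma_N$ is a signed sum of at most $N^C$ positive measures, each the image of $|\beta|\,dk$ under a function $\lambda(k)$ of complexity $N^C$.

Let $J$ be an interval of length at most $\Delta=e^{-2n}$ containing a point $E\in I$. For $k\in\Omega\setminus Z_n(E)$, the site $o$ is $n$-regular. By (2.1),
$$\|(H_N(k)-E)w_o-\delta_o\|\le e^{-\sqrt n/2},$$
and hence $\|1_J(H_N(k))\delta_o\|\le2\Delta e^n+e^{-\sqrt n/2}$. The set $Z_n(E)$ has area at most $n^Cr(n)$. So each of the positive measures gives $J$ mass at most
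$$CN\big(e^{-\sqrt n/2}+n^Cr(n)\big)\le\xi^3,\qquad\xi=e^{-n^\tau/6}.$$

Lemma 7.1 in Appendix 1 now gives
$$\|\sigma_N(\cdot-h)-\sigma_N\|\le N^C\big(\xi+|h|e^{2n}\big).$$
Average this against $p_\eta(h)$. The region $|h|>\sqrt\eta$ has $p_\eta$-mass at most $\sqrt\eta$. The resulting bound is $N^C(\xi+e^{2n}\sqrt\eta)$. It is less than $1/N$, because $N=n^{K^2}$ and $\eta\le e^{-n^4}$. ∎

### 6.3. Proof of Theorem 1.1

Let $I'$ be a closed interval in the interior of $I$. Then
$$\|(\nu_N-\sigma_N)*p_\eta\|_{L^1(I')}\le C_{I'}N\eta.$$
Use this estimate, (6.3) and Lemma 6.2 with $\eta=r(M)$ and with $\eta=r(N)$. For all large $i$ we obtain
$$\big\|\nu*p_{r(L_{i+1})}-\nu*p_{r(L_i)}\big\|_{L^1(I')}\le\frac3{L_{i+1}}.$$
The right-hand side is summable, so $\nu*p_{r(L_i)}$ converges in $L^1(I')$. The same sequence converges weakly to $\nu$. Hence $\nu$ is absolutely continuous in the interior of $I'$.

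The restriction on $\varepsilon$ in Lemma 3.1 is independent of the basis vector and of the shift. The theorem follows. ∎

## 7. Appendices

### 7.1. Appendix 1. Translates of semi-algebraic image measures

**Lemma 7.1.** *Let $\lambda$ and $\beta$ be functions of complexity $B$ on a set $X\subset Q$, with $0\le\beta\le B$. Let $\sigma$ be the image of $\beta\,dk$ under $\lambda$. Suppose that $\sigma(J)\le\xi^3$ for every interval $J$ of length at most $\Delta$, where $0<\xi<1$. Then*
$$\|\sigma(\cdot-h)-\sigma\|\le CB^C\big(\xi+|h|/\Delta\big).$$

*Proof.* Discard the null set off which $\lambda$ is locally $C^1$. The set $\{\beta\le2\xi\}$ carries mass at most $C\xi$.

Let $X_1$ be the set where $\beta>2\xi$ and both partial derivatives of $\lambda$ are at most $\Delta/2$ in modulus. It contains no axis-parallel square of side $\xi$. Indeed, such a square would put mass at least $2\xi^3$ into an interval of length $\Delta$.

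The points of $X_1$ that are not left ends of horizontal segments of length $\xi$ in $X_1$ have area at most $CB^C\xi$. The remaining points form a set of complexity $B^C$ with no vertical segment of length $\xi$, so they obey the same bound. Thus $X_1$ carries mass at most $CB^C\xi$.

Split the rest of $X$ into two sets, on the $l$-th of which $|\partial_l\lambda|>\Delta/2$. A line in the $l$-th coordinate direction meets that set in finitely many points and at most $B^C$ intervals on which $\lambda$ is strictly monotone and $\beta/|\partial_l\lambda|$ is monotone.

The image measure of each such interval has a density that is monotone on its support and bounded by $2B/\Delta$. Translation by $h$ changes this density by at most $4B|h|/\Delta$ in $L^1$. Summing over the intervals and integrating over the lines proves the lemma. ∎

### 7.2. Appendix 2. Proof of Corollary 1.2

*Exceptional energies.* In (1.4), $\det(h_1-E)=E^2-|f|^2$. On a line, $f$ is a finite sum of exponentials. Its modulus is constant only if at most one exponent survives, since otherwise the two extreme exponents produce a nonzero oscillating term in $|f|^2$.

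Let $v$ be the direction of the line. If $v$ is parallel to no $e_i$, the three numbers $v\cdot e_i$ are distinct. For $t_3=0$ this gives three exponents. For $t_3\ne0$, note that each $e_i$ is the midpoint of a side of the triangle with vertices $-2e_1,-2e_2,-2e_3$. The largest and smallest exponents therefore each occur once. In both cases $|f|$ is nonconstant.

If $v=e_1$, write $k\cdot e_1=s$ and $k\cdot e_{2,3}=-s/2\pm\varphi$. Up to a unimodular factor,
$$f=(1+2t_3\cos2\varphi)e^{is}+2\cos\varphi\,e^{-is/2}+t_3e^{-2is}.$$
For $t_3=0$, the modulus is constant exactly when $\cos\varphi=0$, and then $|f|=1$. For $t_3\ne0$, constancy requires $\cos\varphi=0$ and $t_3=\frac12$. The directions $e_2,e_3$ are symmetric to $e_1$.

Hence $\mathcal E=\{\pm1\}$ for $t_3=0$, and $\mathcal E=\varnothing$ for $t_3\notin\{0,\frac12\}$. Since $H$ is bounded uniformly in $y$ and $|\varepsilon|\le1$, parts 1 and 2 follow from Theorem 1.1.

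*Angles.* The pair $(\Lambda_1^*,\Lambda_2^*)$ is a rotated and rescaled copy of $(\Lambda_1,\Lambda_2)$. So (1.3) reduces to
$$|a-e^{i\theta}b|\ge\gamma(|a|+|b|)^{-\mu},\qquad a,b\in\mathbb Z[e^{i\pi/3}],\quad(a,b)\ne(0,0).$$
By the Borel–Cantelli lemma, this holds for almost every $\theta$, with $\mu=5$ and some $\gamma>0$.

For $\theta=30^\circ$, put $\zeta=e^{i\pi/6}$. This number does not belong to $\mathbb Q(e^{i\pi/3})$, so $a^2-\zeta^2b^2$ is a nonzero element of $\mathbb Z[e^{i\pi/3}]$. Therefore $|a-\zeta b|\,|a+\zeta b|\ge1$, and the condition holds with $\mu=1$. ∎
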